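\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Dil}{\mathrm{Dil}}

\begin{document}

\title[Branches of the principal component]{Murphy's law for the branches of the principal component of the Hilbert scheme of points in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The closure of the locus of $n$ distinct points in $\Hilb^n(\C^d)$ is called the principal, or smoothable, component. We denote it by $P_{n,d}$ and give it the reduced structure. It is smooth for $d\le 2$ \cite{Fo}. In this paper we ask how singular it can be for a fixed $d\ge 3$.

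Haiman conjectured that the isospectral Hilbert scheme over $P_{n,d}$ is always normal and Cohen--Macaulay \cite[Conjecture 5.2.1]{Ha}. This would imply the same for $P_{n,d}$. Lee \cite[Theorem A]{Lee} asserted that $P_{9,8}$ is not Cohen--Macaulay at $\mathfrak m^2$. Ga\l\k{a}zka and Micha\l ek \cite{GM} report a gap in that proof, pointed out by Jelisiejew and Sammartano, and they prove that $P_{10,9}$ is not Gorenstein. Ercan \cite{Ec} proved that the isospectral scheme is not normal for $d\ge3$ and large $n$. He also lists a preprint of Ga\l\k{a}zka \cite{Ga} on the nonnormality and depth of $P_{n,d}$. We have not seen it, and we claim no priority for the bare failure of normality or of the Cohen--Macaulay property.

We show that every conceivable singularity appears, and that it appears already for $d=3$. By a \emph{branch} of a variety at a point we mean an irreducible component of its analytic germ.

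\begin{theoremalpha}\label{A}
Let $X$ be a reduced equidimensional scheme of finite type over $\Q$, and let $x\in X(\C)$. There is an $n_0$ such that, for all $d\ge3$ and $n\ge n_0$, a union of branches of $P_{n,d}$ at some point is isomorphic to
$$(X_\C,x)\times(\C^{nd-\dim X},0).$$
In particular, up to a smooth factor, every normal singularity defined over $\Q$ occurs on the normalization of $P_{n,3}$ for all large $n$.
\end{theoremalpha}

The range $d\ge 3$ is optimal. The hypotheses on $X$ are properties of $P_{n,d}$ itself. For the question studied by Lee we obtain the following.

\begin{theoremalpha}\label{B}
There is an $n_0$ such that, for all $d\ge3$ and $n\ge n_0$, neither $P_{n,d}$ nor any normal variety mapping finitely onto it is Cohen--Macaulay. For all but finitely many pairs $(d,j)$ with $d\ge3$ and $j\ge2$, these failures occur over the point $\mathfrak m^j$.
\end{theoremalpha}

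Thus Haiman's conjecture cannot be repaired by normalizing. We do not prove that the union of branches in Theorem~\ref{A} is the whole germ of $P_{n,d}$. Also, our $n$ is large, so the case $(n,d)=(9,8)$ is not decided here.

Universality statements of this kind go back to Mn\"ev and to Vakil \cite{Va}. For Hilbert schemes of points, Erman \cite{Er} proved Murphy's law for the Hilbert function strata of homogeneous ideals, and Jelisiejew \cite{Je} proved it up to retraction for $\Hilb(\C^{16})$. Those results do not locate the singularities on the principal component.

We now describe the construction. We shrink a configuration of distinct points to the origin, and at the same speed we move it into special position. Let $S_k$ be the space of forms of degree $k$ in $x_0,\dots,x_3$, identified with the polynomials of degree $\le k$ on $\C^3$. Points of $\PP^3$ are represented by vectors in $\C^4$. For a finite set $\Gamma\subset\PP^3$, let $I_k(\Gamma)\subset S_k$ be the space of forms vanishing on $\Gamma$.

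\begin{defn}
Let $I\subset I_k(\Gamma)$ be a subspace. A \emph{motion} of $(\Gamma,I)$ consists of vectors $v_z\in\C^4$ for $z\in\Gamma$ and a linear map $\phi:I\to S_{k-1}$ such that
$$\partial_{v_z}f(z)=\phi(f)(z)\qquad(f\in I,\ z\in\Gamma).$$
It is \emph{trivial} if there is an $e\in\C^4$ with $v_z\equiv e \pmod z$ for all $z$. For $k\ge3$, we call $\Gamma$ \emph{$k$-rigid} if $I_{k-1}(\Gamma)=0$, if $\Gamma$ imposes independent conditions on $S_{k+1}$, and if every motion of $(\Gamma,I_k(\Gamma))$ is trivial.
\end{defn}

Only the class of $v_z$ modulo $z$ matters. To \emph{subtract} $e$ from a motion is to replace $(v_z,\phi)$ by $(v_z-e,\phi-\partial_e)$. For $\Gamma\subset\C^3$, a motion is a first order deformation that preserves the leading forms of $I$. The trivial ones come from the $4$-dimensional group $\Dil$ of translations and dilations. The map from configurations to their leading forms was studied in \cite{EV} and \cite{Ec}. Ercan checked the corresponding rank condition by computer for $96\le n\le105$ general points of $\C^3$.

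Suppose that $\Gamma\subset\C^3$ has $n$ points, and that evaluation $S_k\to\C^\Gamma$ has rank $r$. The \emph{stratum} of $\Gamma$ is the subspace of the germ $((\C^3)^n,\Gamma)$ defined by the minors of size $r+1$ of the evaluation matrix. Two germs are \emph{smoothly equivalent} if they become isomorphic after each is multiplied by a smooth germ.

\begin{thm}\label{strata}
Let $Z$ be a scheme of finite type over $\Q$, and let $z\in Z(\C)$. For some $k$ there is a $k$-rigid set $\Gamma\subset\C^3$ whose stratum is smoothly equivalent to $(Z_\C,z)$.
\end{thm}

For an ideal $\mathfrak b\subset\mathcal O$ on a smooth space, let $D(\mathfrak b)=\Spec\mathcal O[t,\mathfrak b/t]$ be the deformation to the normal cone.

\begin{prop}\label{branch}
Let $\Gamma\subset\C^3$ be a $k$-rigid set of $n$ points, and let $\mathfrak b$ be the ideal of its stratum. The germ of $D(\mathfrak b)$ at any point over $\Gamma$ with $t=0$ is smoothly equivalent to a union of branches of $P_{n,3}$.
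\end{prop}

\begin{lem}\label{blowup}
Let $X$ be as in Theorem~\ref{A}, and let $x$ be a singular point. There are an ideal $\mathfrak a$ in a polynomial ring over $\Q$ and a complex point $z$ of $V(\mathfrak a)$ with the following property. Whenever $(V(\mathfrak b),z')$ is smoothly equivalent to $(V(\mathfrak a),z)$, the germ of $D(\mathfrak b)$ at some point over $z'$ with $t=0$ is smoothly equivalent to $(X_\C,x)$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{A}]
We may assume that $x$ is singular. Apply Theorem~\ref{strata} to the scheme $V(\mathfrak a)$ of Lemma~\ref{blowup}. Proposition~\ref{branch} then gives a union of branches of some $P_{n,3}$ that is smoothly equivalent to $(X_\C,x)$.

Two operations multiply a germ of the principal component by a smooth factor. One is to add a disjoint reduced point. The other is to replace $Y\subset\C^3$ by the graph in $\C^d$ of $d-3$ functions on $Y$; such graphs form an open subset of $\Hilb^n(\C^d)$ which is a vector bundle over $\Hilb^n(\C^3)$. Adding enough points and passing to a graph proves the theorem.
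\end{proof}

The main difficulty in Theorem~\ref{strata} is rigidity, which comes from the first of the next two propositions. The second follows from a refinement of its proof.

\begin{prop}\label{background}
Let $C\subset\PP^3$ be a nonempty finite union of lines, and let $J_k\subset S_k$ be the space of forms singular along $C$. For all large $k$ there is a finite set $\Theta\subset\PP^3\setminus C$ such that
\begin{enumerate}
\item[(i)] $I_{k-1}(\Theta)=0$;
\item[(ii)] evaluation $J_k\to\C^\Theta$ is surjective;
\item[(iii)] every motion of $(\Theta,J_k\cap I_k(\Theta))$ is trivial.
\end{enumerate}
\end{prop}

\begin{prop}\label{serre}
For some $n$, the variety $P_{n,3}$ does not satisfy Serre's condition $(S_2)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{B}]
The cone over the Segre product of a smooth plane cubic and $\PP^1$ is normal but not Cohen--Macaulay. So Theorem~\ref{A} gives the first assertion for the normalization. By the trace, the structure sheaf of the normalization is a direct summand of that of any normal finite cover, so the assertion holds for these covers too. Proposition~\ref{serre} and the two operations above give it for $P_{n,d}$.

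Let $Y\subset\C^3$ be a subscheme of length $n_1$ over which one of these failures occurs. If $j\ge n_1$ or $d\ge n_1+3$, we can embed $Y$ in $\C^d$ as a graph so that the polynomials of degree $<j$ surject onto $\mathcal O_Y$. Add general points until this map is bijective. The resulting subscheme tends to $\mathfrak m^j$ under dilation. The locus of failure is closed and invariant under dilation, so it contains $\mathfrak m^j$.
\end{proof}

\section{Local equations of the strata of distinct points}\label{secstrata}

In this section we deduce Theorem~\ref{strata} from Proposition~\ref{background}.

We use the following form of Mn\"ev--Sturmfels universality \cite{LV}. The germ $(Z_\C,z)$ is smoothly equivalent to a germ of a scheme parametrizing distinct marked points and distinct marked lines in $\PP^2$ with prescribed incidences. (In \cite{LV} a projective frame is fixed, which removes a factor $PGL_3$.) We discard the points lying on no line, add three general lines, and mark all intersection points on the new lines. This changes the germ only by smooth factors.

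Now impose the same incidences in the dual space of $\PP^3$. In any family, the three new lines span a plane. This plane contains every marked line, since that line has two distinct marked points on the new lines. So again the germ changes by a smooth factor. A marked line with marked points $q_1,q_2,\dots$ can be replaced by the conditions that each triple $\{q_1,q_2,q_j\}$ is collinear. Hence $(Z_\C,z)$ is smoothly equivalent to a germ $\mathcal M$ that parametrizes distinct planes $\Sigma_i\subset\PP^3$, subject to the condition that certain designated triples of them contain a common line.

For each designated triple, choose two general points on its common line. We call them \emph{shared points}, and assign them to the three planes of that triple only. Fix $\delta\ge3$ so that forms of degree $\delta-3$ take arbitrary values at the shared points. In $\Sigma_i$, take a general line through each shared point assigned to it, and add general lines to obtain a curve $E_i$ of degree $\delta$. Put $C=\bigcup E_i$. Different curves $E_i$ meet only at shared points. At a shared point, $C$ consists of three non-coplanar lines.

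Let $k$ be large. Let $\gamma_i$ be a general form of degree $k+3-\delta$ vanishing at the shared points of $E_i$, and put
$$G_i=E_i\cap\{\gamma_i=0\},\qquad \Gamma=\Theta\cup\bigcup_iG_i ,$$
with $\Theta$ as in Proposition~\ref{background}. We choose the plane at infinity to miss $\Gamma$.

Each $G_i$ is a reduced complete intersection of three forms whose degrees add up to $k+4$. The Cayley--Bacharach theorem \cite{EGH} gives the following facts. The set $G_i$ imposes independent conditions on $S_{k+1}$. Up to a scalar there is exactly one relation $\sum_{z\in G_i}\nu_{i,z}f(z)=0$ on $S_k$, and every $\nu_{i,z}$ is nonzero. For $0\le j\le k$, the spaces $S_j|_{G_i}$ and $S_{k-j}|_{G_i}$ are orthogonal complements under the pairing $\sum\nu_{i,z}f(z)g(z)$.

\begin{lem}\label{glue}
The set $\Gamma$ imposes independent conditions on $S_{k+1}$, and its relations on $S_k$ are spanned by the $\nu_i$. For every $f\in I_k(G_i)$ there is an $f'\in I_k(\Gamma)$ with $df'=df$ at all points of $G_i$.
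\end{lem}

\begin{proof}
By Proposition~\ref{background}(ii), the values of a form on $\Theta$ can be changed at will without changing its values or differentials along $C$. So we may ignore $\Theta$. Sections on the curves $E_i$ that agree at the shared points glue to a section on $C$, which comes from a form when the degree is large. This proves the first sentence.

Let $C_i=\bigcup_{j\ne i}E_j$, and let $2E_i$ be defined by the square of the ideal sheaf of $E_i$. At a shared point of $E_i$ their ideals are $(x,yz)$ and $(y,z)^2$ in suitable coordinates. So their intersection is the first infinitesimal neighborhood of that point in $C_i$. On each $E_j$ with $j\neq i$, take a section $\gamma_jg_j$ with $\deg g_j=\delta-3$ whose derivative along $E_j$ agrees with that of $f$ at the points of $E_i\cap E_j$. These sections vanish at all shared points, and they glue with $f|_{2E_i}$. The scheme $2E_i\cup C_i$ does not depend on $k$, so for large $k$ the glued section comes from a form $f'$.
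\end{proof}

In particular, the differentials of $I_k(\Gamma)$ span the cotangent space at every point of $G_i$. It follows that $\Gamma$ is $k$-rigid. Indeed, by Proposition~\ref{background}(iii) we may subtract a vector from any motion so that it vanishes on $\Theta$. Then $\phi=0$ by (i), and so the motion vanishes on each $G_i$.

Let $g_1,g_2,g_3$ be equations of $G_i$, of degrees $e_1,e_2,e_3$. Sending a nearby triple of forms to its zeros gives a map to $(\C^3)^{G_i}$. The image of its differential is
\begin{equation}\label{tangentci}
\{v:\ (\partial_{v_z}g_j(z))_{z\in G_i}\in S_{e_j}|_{G_i}\text{ for }j=1,2,3\}.
\end{equation}
The dimension of this space depends only on the degrees. So the map has constant rank, and is a submersion onto a smooth germ. Let $\mathcal D_i$ be the preimage of this germ in $(\C^3)^\Gamma$.

\begin{lem}\label{equations}
The stratum of $\Gamma$ is the scheme-theoretic intersection $\bigcap\mathcal D_i$.
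\end{lem}

\begin{proof}
Choose a point $z_i\in G_i$ that is not shared, for each $i$, and let $\Gamma^\circ$ be $\Gamma$ with these points removed. By Lemma~\ref{glue}, $\Gamma^\circ$ imposes independent conditions on $S_k$, and $I_k(\Gamma^\circ)=I_k(\Gamma)$. As the points move, the spaces $I_k(\Gamma^\circ)$ form a vector bundle. Let $\mathfrak r_i$ be the ideal generated by the functions $f(z_i)$, for sections $f$ of this bundle. The ideal of the stratum is $\sum\mathfrak r_i$.

By the Cayley--Bacharach theorem, $\mathfrak r_i$ vanishes on $\mathcal D_i$. Since $\mathcal D_i$ is smooth, it suffices to show that every tangent vector $v$ of $V(\mathfrak r_i)$ is tangent to $\mathcal D_i$. Differentiating $\nu_{i,z_i}f(z_i)=\sum_{z\in G_i}\nu_{i,z}f(z)$ gives
$$\sum_{z\in G_i}\nu_{i,z}\,\partial_{v_z}f(z)=0\qquad(f\in I_k(\Gamma)).$$
By Lemma~\ref{glue} this holds for all $f\in I_k(G_i)$. Taking $f\in g_jS_{k-e_j}$ shows that $v$ lies in \eqref{tangentci}.
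\end{proof}

\begin{proof}[Proof of Theorem~\ref{strata}]
Consider the germ that parametrizes a configuration near $\Gamma$ together with, for each $i$, a triple of forms near the equations of $G_i$ and vanishing at the points labelled by $G_i$. It is smooth over $\bigcap\mathcal D_i$.

It is also smooth over $\mathcal M$. Indeed, for a designated triple, the two shared points move freely on the intersection line of the first two planes. The third plane contains both points if and only if it contains that line, and this holds over any base. The shared points impose independent linear conditions on the forms of degrees $\delta$ and $k+3-\delta$. The other points of $G_i$ are determined by the forms, and the points of $\Theta$ are free. Lemma~\ref{equations} completes the proof.
\end{proof}

\section{Local branches of the principal component}

In this section we prove Proposition~\ref{branch}.

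\begin{lem}\label{weightone}
If $\Gamma\subset\C^3$ is $k$-rigid, then for any choice of origin some $f\in I_k(\Gamma)$ has a nonzero homogeneous part of degree $k-1$.
\end{lem}

\begin{proof}
Otherwise $\sum_{j=1}^3 x_j\partial_jf-kf$ has degree $\le k-2$ for every $f\in I_k(\Gamma)$. Then the vectors $x_1(z)z\in\C^3$ define a motion. If it were trivial, $\Gamma$ would lie on a quadric $x_1^2=c+c'x_1$. This contradicts $I_{k-1}(\Gamma)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{branch}]
Put the center of mass of $\Gamma$ at the origin. Choose a monomial basis $\mathcal B$ of $\C^\Gamma$ adapted to the filtration by degree. It consists of all monomials of degree $<k$ and some monomials of degrees $k$ and $k+1$. Write $|u|$ for the degree of a monomial $u$. On configurations $\Gamma'$ near $\Gamma$ we have unique expansions
\begin{equation}\label{expansion}
u=\sum_{b\in\mathcal B}c_{u,b}(\Gamma')\,b .
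\end{equation}
The coefficients $c_{u,b}$ with $|u|=k$ and $|b|=k+1$ vanish at $\Gamma$, and they form a presentation matrix of the cokernel of evaluation on $S_k$. Hence they generate $\mathfrak b$.

The ideal $\mathfrak b$ is invariant under $\Dil$. Take the slice to this action on which the center of mass is $0$ and one nonzero coordinate of one point is fixed. Locally $D(\mathfrak b)\cong\C^4\times D'$, where $D'$ is the deformation to the normal cone formed on the slice. The space $D'$ is reduced of pure dimension $3n-3$. It is embedded by $\Gamma'$, $t$ and the functions
$$\xi_{u,b}=c_{u,b}/t\qquad(|u|=k,\ |b|=k+1).$$

The subschemes with basis $\mathcal B$ form an affine open subset of $\Hilb^n(\C^3)$, on which the expansion coefficients are coordinates \cite[Chapter 18]{MS}. For $t\ne0$, the coordinates of $t\Gamma'$ are
\begin{equation}\label{scaled}
t^{|u|-|b|}c_{u,b}(\Gamma')\qquad(u\notin\mathcal B,\ b\in\mathcal B).
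\end{equation}
The only ones with a negative exponent are the $\xi_{u,b}$. So $(\Gamma',t)\mapsto t\Gamma'$ extends to a morphism $D'\to P_{n,3}$. Composing with translations gives $D'\times\C^3\to P_{n,3}$.

Consider a Zariski tangent vector in the kernel of the differential, at a point over $\Gamma$ with $t=0$. The center of mass shows that its translation part is zero. The $\xi_{u,b}$ are among the coordinates \eqref{scaled}, so $\dot\xi_{u,b}=0$. By Lemma~\ref{weightone}, some $c_{u,b}(\Gamma)$ with $|u|=k$ and $|b|=k-1$ is nonzero, so $\dot t=0$. Therefore $\dot c_{u,b}=0$ whenever $|u|=k$ and $|b|\ge k$. The polynomials $u-\sum c_{u,b}(\Gamma)b$ with $|u|=k$ span $I_k(\Gamma)$. Differentiating \eqref{expansion} now shows that $\dot\Gamma'$ is a motion. It is trivial and tangent to the slice, so it is zero.

Thus $D'\times\C^3\to P_{n,3}$ is a closed embedding of germs. Both are reduced of pure dimension $3n$, so the image is a union of branches.
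\end{proof}

\section{Proof of Lemma~\ref{blowup}}

The coordinate change below is the one in Tougeron's implicit function theorem.

\begin{proof}[Proof of Lemma~\ref{blowup}]
We may assume that $X$ is affine. Noether normalization and a primitive element give a finite birational map from $X$ to a hypersurface $X_0=\{f(w,y)=0\}$. Here $w=(w_1,\dots,w_{\dim X})$, and $f\in\Q[w,y]$ is squarefree and monic in $y$. Put $g=\partial f/\partial y$. It is coprime to $f$, and $g\mathcal O_X\subset\mathcal O_{X_0}$. So $\mathcal O_X=\mathcal O_{X_0}[u_1/g,\dots,u_r/g]$ for some polynomials $u_j$. Set
$$\mathfrak a=(g^3,\ f,\ g^2u_1,\dots,g^2u_r),$$
and let $z$ be the image of $x$. Since $x$ is singular, $g(z)=0$, and so $z\in V(\mathfrak a)$.

The open subset of $D(\mathfrak a)$ where $g^3/t\ne0$ is $\C^*\times\Spec A$, where
$$A=A_0[u_1/g,\dots,u_r/g],\qquad A_0=\C[w,y,s]/(f-sg^3).$$
Write $f(w,y+g^2\eta)=f+g^3\eta+g^4\eta^2R(w,y,\eta)$. Near $(z,0)$, solve $\eta+g\eta^2R=-s$ for an analytic function $\eta(w,y,s)$ that vanishes on $s=0$. Then
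$$(w,y,s)\longmapsto(w,y+g^2\eta,s)$$
is a local automorphism. It pulls $f$ back to $f-sg^3$, it pulls $g$ back to a unit times $g$, and it fixes each $u_j$ modulo $g^2$. Hence it identifies $\Spec A_0$ with $X_0\times\C$ near $(z,0)$, and it identifies the algebras generated by the $u_j/g$ on the two sides. So $\Spec A$ has the germ $(X_\C,x)\times(\C,0)$ at a point over $z$. At the corresponding points of $D(\mathfrak a)$ we have $t=0$.

It remains to pass from $\mathfrak a$ to $\mathfrak b$. Adding a variable to the ambient space multiplies $D(\mathfrak a)$ by $\C$, whether or not the variable is also added to the ideal. Two embeddings of one germ into smooth germs of equal dimension are isomorphic. So $\mathfrak a$ and $\mathfrak b$ become isomorphic after finitely many such steps.
\end{proof}

\section{Proof of Proposition~\ref{background}}\label{secbackground}

The set $\Theta$ is a modification of the interpolation set of Chung and Yao \cite{CY}, which consists of the triple points of $k+2$ general planes.

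Choose $m$ distinct planes, called \emph{special}, such that every line of $C$ lies on at least three of them. Put $N=(m+10)^2$. For large $k$, add $k+2-m$ \emph{ordinary} planes. Write $H_a=\{h_a=0\}$ for the $k+2$ planes, and choose a set $\Delta_a$ of $N$ points on each. All choices are generic: the coefficients of the ordinary $h_a$, and three free coordinates of each chosen vector, are algebraically independent over a finitely generated field $K$ containing the coefficients of the special $h_a$.

We will use two consequences of genericity. First, no nonzero form of degree $\le m+8$ on $H_a$ vanishes at $N-3$ points of $\Delta_a$. Second, a count of transcendence degrees gives the following.

\smallskip
\noindent$(*)$ \emph{If $K'$ is generated over $K$ by $c$ elements, then for all but at most $c$ ordinary indices $b$ the data $(h_b,\Delta_b)$ are generic over $K'$.}
\smallskip

\noindent Whenever we use $(*)$, the number $c$ is bounded independently of $k$.

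A pair or triple of distinct indices is \emph{admissible} if it contains at most one special index. An admissible triple defines a \emph{triple point} $z_{abc}=H_a\cap H_b\cap H_c$, which lies on no other plane of the arrangement. Let $\Theta$ consist of these triple points and all the sets $\Delta_a$. Sums over pairs will run over unordered admissible pairs. Put
$$\Pi=\prod_ah_a,\qquad\Pi_l=\Pi/h_l,\qquad\sigma=\prod_{s\text{ special}}h_s.$$

Let $\chi\in S_{k-1}$, and define $\zeta_{abc}$ by $\chi(z_{abc})=\zeta_{abc}\,(\Pi/h_ah_bh_c)(z_{abc})$. The form $\chi-\sum\zeta_{abc}\Pi/h_ah_bh_c$ vanishes at all triple points. The intersection of two ordinary planes contains $k$ of them, so the form vanishes on that line. Therefore, on an ordinary plane $H_l$,
\begin{equation}\label{interp}
\frac{\chi}{\Pi_l}=\sum_{a,b\ne l}\frac{\zeta_{abl}}{h_ah_b}+\frac\psi\sigma,\qquad\deg\psi=m-2 .
\end{equation}
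This has the following consequence, which proves (i).

\smallskip
\noindent$(\dagger)$ \emph{If $\chi\in S_{k-1}$ vanishes at the triple points and on $\Delta_l$ for all ordinary $l$, then $\chi$ is $\Pi/\sigma$ times a form of degree $m-3$. If it also vanishes at $N-3$ points of a special $\Delta_s$, then it vanishes on $H_s$. If this holds for all special $s$, then $\chi=0$.}
\smallskip

Let $\Lambda$ be the space of arrays $\lambda=(\lambda_{ab})$ indexed by admissible pairs, and put
$$f_\lambda=\Pi\sum\frac{\lambda_{ab}}{h_ah_b}\in J_k .$$
These forms vanish at the triple points. At $q\in\Delta_a$, the form $f_\lambda$ vanishes if and only if
$$\ell_q(\lambda):=\sum_b\lambda_{ab}/h_b(q)$$
does. Let $\Lambda_0$ be the common kernel of all the $\ell_q$. Let $\Lambda_0^l\subset\Lambda_0$ be the subspace on which the row $(\lambda_{lb})_b$ is zero. A linear functional that vanishes on $\Lambda_0$ has the form $\sum\alpha_q\ell_q$, and its coefficient at the pair $\{a,b\}$ is
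\begin{equation}\label{alpha}
\alpha_a(h_b)+\alpha_b(h_a),\qquad\text{where }\ \alpha_a(h)=\sum_{q\in\Delta_a}\frac{\alpha_q}{h(q)} .
\end{equation}
Here and below $h$ denotes a variable linear form.

\begin{lem}\label{indep}
Let $O$ be a set of at most six indices. Let $\mathcal U$ be the space of functions of $h$ spanned by $1$ and the $1/h(p)$ with $p\in\bigcup_{l\in O}\Delta_l$, and let $\mathcal U^2$ be the span of their pairwise products. For $a\notin O$, let
$$\beta_a(h)=\sum_{q\in\Delta_a}\beta_q(h)/h(q),\qquad\beta_q\in\mathcal U,$$
and let $\gamma\in\mathcal U^2\otimes\mathcal U^2$ be symmetric. Suppose that
$$\beta_a(h_b)+\beta_b(h_a)+\gamma(h_a,h_b)=0$$
for all admissible pairs disjoint from $O$. Then all $\beta_q$ and $\gamma$ are zero.
\end{lem}

\begin{proof}
If $q$ is a general point of a plane $H_a$ with $a\notin O$, then no nonzero element of $\mathcal U$ vanishes on the hyperplane $h(q)=0$. So for distinct such points $q$, the spaces $\mathcal U/h(q)$ are linearly independent, even modulo $\mathcal U^2$.

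Fix $a_0\notin O$. Let $A$ consist of $a_0$ and $2N\dim\mathcal U+\dim\mathcal U^2$ further ordinary indices outside $O$. Let $K'$ be generated over $K$ by the data of the indices in $A\cup O$, and by the coefficients of $\gamma$ and of the $\beta_a$ with $a\in A$. By $(*)$, some ordinary $b\notin A\cup O$ is generic over $K'$.

The vector $\eta=(\beta_a(h_b)+\gamma(h_a,h_b))_{a\in A}$ is defined over $K'(h_b)$. By hypothesis it lies in
$$W(\Delta_b)=\operatorname{span}\{(u(h_a)/h_a(q))_{a\in A}:\ u\in\mathcal U,\ q\in\Delta_b\}.$$
Since $\Delta_b$ is generic over $K'(h_b)$, it also lies in $W(\Delta')$ for a second, independent generic set $\Delta'\subset H_b$ of $N$ points. The ordinary $h_a$ with $a\in A$ are generic with respect to $\mathcal U$, $\Delta_b$ and $\Delta'$. So the first paragraph gives $W(\Delta_b)\cap W(\Delta')=0$, and $\eta=0$.

As $h_b$ is generic over $K'$, we get $\beta_a(h)+\gamma(h_a,h)=0$ identically in $h$, for all $a\in A$. By the first paragraph, $\beta_q=0$ for $q\in\Delta_a$, and $\gamma(h_a,\cdot)=0$. The latter holds for at least $\dim\mathcal U^2$ generic forms $h_a$, so $\gamma=0$. Since $a_0$ was arbitrary, we are done.
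\end{proof}

Taking $\gamma=0$ and constant $\beta_q$, we see that the $\ell_q$ with $q\in\bigcup_{a\notin O}\Delta_a$ are independent on the arrays supported away from $O$. For $O=\emptyset$ this says that the $f_\lambda$ take arbitrary values on $\bigcup\Delta_a$. The multiples of the forms $\Pi/h_ah_bh_c$ by linear forms lie in $J_k$, and they take arbitrary values at the triple points. This proves (ii).

For a fixed index $l$ we write
$$f_\lambda=\Pi_l\,(F+h_lF'),\qquad F=\sum_b\frac{\lambda_{lb}}{h_b},\qquad F'=\sum_{a,b\ne l}\frac{\lambda_{ab}}{h_ah_b}.$$
For $\lambda\in\Lambda_0$, $p\in\Delta_l$ and $v\in\C^4$ we have
\begin{align}
\partial_vf_\lambda(p)&=\Pi_l(p)\,\big(\partial_vF(p)+h_l(v)F'(p)\big),\label{dextra}\\
\partial_vf_\lambda(z_{abl})&=\frac{\Pi}{h_ah_bh_l}(z_{abl})\,\big(\lambda_{ab}h_l(v)+\lambda_{la}h_b(v)+\lambda_{lb}h_a(v)\big).\label{dtriple}
\end{align}

\begin{lem}\label{jets}
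\emph{(a)} Every row $(\lambda_{lb})_b$ for which $F$ vanishes on $\Delta_l$ extends to an element of $\Lambda_0$.

\emph{(b)} For an admissible triple $\{a,b,l\}$, the functional $\lambda_{ab}$ is nonzero on $\Lambda_0^l$. Hence the $df_\lambda$ with $\lambda\in\Lambda_0$ span the cotangent space at every triple point.

\emph{(c)} For each $l$, the map $\Lambda_0\to\bigoplus_{p\in\Delta_l}T_p^*$ given by $\lambda\mapsto df_\lambda$ is surjective.
\end{lem}

\begin{proof}
Part (a) follows from the independence of the $\ell_q$ for $O=\{l\}$. For (b), say that $a$ is ordinary. Choose row $a$ with $\lambda_{ab}=1$ and $\lambda_{al}=0$, and use its other entries to satisfy the conditions at $\Delta_a$. Then extend it, using $O=\{a,l\}$.

For (c), suppose that $\sum_p\partial_{u_p}f_\lambda(p)/\Pi_l(p)$ vanishes on $\Lambda_0$, and compare \eqref{dextra} with \eqref{alpha}. On the pairs avoiding $l$, Lemma~\ref{indep} gives $h_l(u_p)=0$ and $\alpha_a=0$ for $a\ne l$. The pairs $\{l,b\}$ and $(*)$ then give $-\sum_ph(u_p)/h(p)^2=\alpha_l(h)$ identically in $h$. The right side has no double poles, so $u_p\in\C p$.
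\end{proof}

Now let $(v,\phi)$ be a motion of $(\Theta,\{f_\lambda:\lambda\in\Lambda_0\})$. To prove (iii), it suffices to show that it is trivial. For an ordinary $l$, let $\mathcal E\subset\C^{\Delta_l}$ be the space of restrictions of the functions $\psi/\sigma$ with $\deg\psi=m-2$. Its dimension is $\rho=\binom m2$.

\begin{lem}\label{vertical}
For each ordinary $l$ there is a number $\theta_l$ such that $h_l(v_z)=\theta_l$ for all $z\in\Theta\cap H_l$.
\end{lem}

\begin{proof}
Put $w_{ab}=h_l(v_{z_{abl}})$, and $w_p=h_l(v_p)$ for $p\in\Delta_l$. Let $\lambda\in\Lambda_0^l$. Apply \eqref{interp} to $\phi(f_\lambda)$, and use \eqref{dextra} and \eqref{dtriple}. We find that the function
$$p\longmapsto\sum_{a,b\ne l}\frac{(w_{ab}-w_p)\lambda_{ab}}{h_a(p)h_b(p)}$$
lies in $\mathcal E$. For $\kappa\in\C^{\Delta_l}$ annihilating $\mathcal E$, put
$$Q(h,h')=\sum_p\frac{\kappa_p}{h(p)h'(p)},\qquad R(h,h')=\sum_p\frac{\kappa_pw_p}{h(p)h'(p)} .$$
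Then the functional
$$B_\kappa(\lambda)=\sum_{a,b\ne l}\big(w_{ab}Q(h_a,h_b)-R(h_a,h_b)\big)\lambda_{ab}$$
vanishes on $\Lambda_0^l$. So for pairs avoiding $l$ we can write
$$w_{ab}Q(h_a,h_b)=R(h_a,h_b)+\alpha_a(h_b)+\alpha_b(h_a).$$

Take two such nonzero vectors $\kappa,\kappa'$ with disjoint supports, and eliminate $w_{ab}$ between the two equations. Lemma~\ref{indep} applies with
$$\beta_q=\alpha_qQ'(h_a,\cdot)-\alpha'_qQ(h_a,\cdot)\quad(q\in\Delta_a),\qquad\gamma=Q'R-QR' .$$
The functions $Q(h_a,\cdot)$ and $Q'(h_a,\cdot)$ are nonzero and have no common poles, so $\alpha=\alpha'=0$. Also
$$0=\gamma(h,h')=\sum_{p,p'}\frac{\kappa_p\kappa'_{p'}(w_p-w_{p'})}{h(p)h(p')\,h'(p)h'(p')} .$$
No three points of $\Delta_l$ are collinear, so the functions $1/h(p)h(p')$ are independent. Hence $w_p$ has a single value $\theta_l$ on the two supports, and $(w_{ab}-\theta_l)Q(h_a,h_b)=0$.

Finally, the points of $\Delta_l$ are generic with respect to the planes. So any $\rho+1$ of them form the exact support of some $\kappa$ annihilating $\mathcal E$. For this $\kappa$ all $Q(h_a,h_b)$ are nonzero, because $1/h_ah_b$ is not of the form $\psi/\sigma$ on $H_l$. As $N\ge2\rho+2$, the lemma follows.
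\end{proof}

\begin{lem}\label{horizontal}
For each ordinary $l$ there is an $e_l\in\C^4$ such that $v_z\equiv e_l\pmod z$ for all $z\in\Theta\cap H_l$.
\end{lem}

\begin{proof}
Subtract a vector so that $\theta_l=0$. We now work with forms on $H_l$, and with vectors in the corresponding three-dimensional space. Let $(\mu_a)_{a\neq l}$ be such that $F=\sum\mu_a/h_a$ vanishes on $\Delta_l$. Extend this row to $\lambda\in\Lambda_0$ by Lemma~\ref{jets}(a). Put $u_{a,b}=h_b(v_{z_{abl}})$, so that $u_{a,b}=\theta_b$ for ordinary $b$. By \eqref{interp}, \eqref{dextra} and \eqref{dtriple}, at every $p\in\Delta_l$ we have
$$-\sum_a\frac{\mu_ah_a(v_p)}{h_a^2}=\sum_a\frac{\mu_a}{h_a}\sum_b\frac{u_{a,b}}{h_b}+\frac\psi\sigma .$$
From the right side subtract $F\sum\theta_b/h_b$, where $b\ne l$ runs over the ordinary indices. This term vanishes on $\Delta_l$. We get $\sum\mu_aX_a\in\mathcal E$, where
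\begin{align*}
X_a(p)&=\frac{h_a(v_p)-\theta_a}{h_a(p)^2}+\sum_{s\text{ special}}\frac{u_{a,s}}{h_a(p)h_s(p)}&&(a\text{ ordinary}),\\
X_s(p)&=\frac{h_s(v_p)}{h_s(p)^2}&&(s\text{ special}).
\end{align*}
So the map $\mu\mapsto\sum\mu_aX_a$ modulo $\mathcal E$ factors through $\mu\mapsto F|_{\Delta_l}$. That is, there is a matrix $(M_{pq})_{p,q\in\Delta_l}$ such that, for all $a\ne l$,
\begin{equation}\label{matrix}
\Big(X_a(p)-\sum_q\frac{M_{pq}}{h_a(q)}\Big)_{p\in\Delta_l}\in\mathcal E .
\end{equation}

By $(*)$, some ordinary $h_a$ is generic over $M$, the $v_p$ and the data of $l$. Multiply \eqref{matrix} by $\sigma h_a^2$. We see that for generic $h$ there are a form $T_h$ of degree $m$ and a number $\theta(h)$ such that
\begin{equation}\label{Th}
T_h(p)=\sigma(p)\Big(h(v_p)-h(p)^2\sum_q\frac{M_{pq}}{h(q)}\Big)\quad(p\in\Delta_l),\qquad T_h\equiv\theta(h)\sigma\pmod h .
\end{equation}
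The form $T_h$ is determined linearly by these values. So it is rational in $h$, with at most simple poles along the loci $h(q)=0$.

Fix $q$, multiply by $h(q)$, and restrict to $h(q)=0$. For a general line $h$ through $q$ we obtain a form $T'_h$ of degree $m$ with values $\sigma(p)h(p)^2M_{pq}$. For two such lines, $T'_hh'^2=T'_{h'}h^2$ on $\Delta_l$, and hence identically. So $h^2$ divides $T'_h$. This means that column $q$ of $M$ agrees with an element of $\mathcal E$ away from the diagonal. We may therefore take $M$ diagonal. Replacing $v_p$ by $v_p-M_{pp}\,p$, we may take $M=0$.

Now $T_h$ is linear in $h$. So $T_h=h(\xi)$ for a vector $\xi$ of forms with $\xi(p)=\sigma(p)v_p$. By \eqref{Th}, the rational function $\theta(h)$ equals $h(\xi(z))/\sigma(z)$ on the pencil of lines through a general point $z$. Thus it has no poles on a general line of the dual plane, and so it has no poles at all. Being homogeneous of degree one, it equals $h(e)$ for some vector $e$. It follows that $\xi(z)\equiv\sigma(z)e\pmod z$ for all $z$. Hence $v_p\equiv e\pmod p$ on $\Delta_l$.

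Subtract $e$ and repeat the reduction to $M=0$. Then $v_p=c_pp$ for some scalars $c_p$, and every $X_a$ lies in $\mathcal E$. For special $s$ this says that $\sigma(p)c_p$ is the value of a form of degree $m-1$ divisible by $h_s$. This form does not depend on $s$, so it is divisible by $\sigma$ and vanishes. Thus $c_p=0$. For ordinary $a$ we are left with
$$-\frac{\theta_a}{h_a^2}+\sum_s\frac{u_{a,s}}{h_ah_s}=\frac\psi\sigma$$
on $\Delta_l$, and hence on $H_l$. The poles along $h_a=0$ give $\theta_a=0$ and then $u_{a,s}=0$, since the points $z_{asl}$ are distinct. So $v_z\equiv0$ at all triple points on $H_l$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{background}]
Two ordinary planes share at least two points of $\Theta$, so all the $e_l$ are equal. Subtract this vector. Then $v_z\equiv0$ on the ordinary planes, and $(\dagger)$ applies to every $\phi(f_\lambda)$. Suppose that $v_p\not\equiv0$ for some $p$ in a special $\Delta_s$. By Lemma~\ref{jets}(c), some $f_\lambda$ is singular at the other points of $\Delta_s$ and has $\partial_{v_p}f_\lambda(p)\ne0$. Then $\phi(f_\lambda)$ vanishes at $N-1$ points of $\Delta_s$ but not at $p$. This contradicts $(\dagger)$.
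\end{proof}

\section{Proof of Proposition~\ref{serre}}

Take any of the sets $\Gamma$ of Section~\ref{secstrata}, with $\Theta$ as in Section~\ref{secbackground}. Let $\Gamma^\circ$ be as in the proof of Lemma~\ref{equations}, and put $n=|\Gamma^\circ|$. Then $n\ge\dim S_{k-1}+2$. The set $\Gamma^\circ$ imposes independent conditions on $S_k$, and it is $k$-rigid for the same reason as $\Gamma$. We will show that the map from configurations of $n$ points to their leading forms is birational modulo $\Dil$, but has a disconnected fiber. We first need rigidity for hyperplanes in $I_k(\Gamma^\circ)$.

\begin{lem}\label{hyperplane}
Let $I'\subset I_k(\Gamma^\circ)$ be a hyperplane, and let $\Theta'\subset\Theta$ be the set of points where the differentials of $I'$ span the cotangent space. Every motion of $(\Theta',I')$ has $\phi=\partial_e$ for some $e$.
\end{lem}

\begin{proof}
Let $\epsilon$ be a functional on $\Lambda_0$ with kernel $\{\lambda:f_\lambda\in I'\}$. Call $\epsilon$ \emph{local} if it is a combination of the $\lambda_{ab}$ with $a,b$ in a set $O$ of at most six indices. In that case, declare the indices of $O$ special; our choice of $N$ allows $m+6$ special planes. The new space $\Lambda_0$ lies in $\ker\epsilon$, and the new set $\Theta$ lies in $\Theta'$ by Lemma~\ref{jets}. By Section~\ref{secbackground}, the motion is trivial on this set, and then $\phi=\partial_e$ by $(\dagger)$.

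Assume now that $\epsilon$ is not local. By \eqref{dtriple}, all triple points lie in $\Theta'$. Call an ordinary index $l$ \emph{exceptional} if the restriction of $\epsilon$ to $\Lambda_0^l$ is a multiple $\tau$, possibly zero, of some $\lambda_{ab}$ or of some $F'(p)$ with $p\in\Delta_l$.

There is at most one exceptional index. Suppose that $l\ne l'$ are both exceptional. Then $\epsilon=\tau+\omega=\tau'+\omega'$ on $\Lambda_0$, where $\omega$ and $\omega'$ involve only rows $l$ and $l'$ respectively. On $\Lambda$ we have $\tau+\omega-\tau'-\omega'=\sum\alpha_q\ell_q$. Let $O$ consist of $l$, $l'$ and the indices of any $\lambda_{ab}$ occurring as $\tau$ or $\tau'$. By Lemma~\ref{indep}, neither $\tau$ nor $\tau'$ is a nonzero multiple of an $F'(p)$, and $\alpha_a=0$ for $a\notin O$. Then $\tau+\omega-\sum_{q\in\Delta_l}\alpha_q\ell_q$ involves only pairs inside $O$. So $\epsilon$ is local, a contradiction.

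Let $l$ be ordinary and not exceptional. By \eqref{dextra}, $\Delta_l\subset\Theta'$. We claim that Lemma~\ref{vertical} holds for $l$. In its proof, each $B_\kappa$ is now a multiple of $\epsilon$ on $\Lambda_0^l$. So any $\rho+2$ points of $\Delta_l$ carry a nonzero $\kappa$ with $B_\kappa=0$ on $\Lambda_0^l$. By genericity, this $\kappa$ vanishes at no more than one of those points, and $Q(h_a,h_b)=0$ for at most one pair. Apply the elimination argument to disjoint sets of $\rho+2$ points. It gives a number $\theta_l$ such that $w_p=\theta_l$ except for at most one point $p_0$, and $w_{ab}=\theta_l$ except for at most one pair $\{a,b\}$.

Now take $\kappa$ supported on $\rho+1$ points other than $p_0$. Then $B_\kappa=(w_{ab}-\theta_l)Q(h_a,h_b)\lambda_{ab}$. Since $l$ is not exceptional, Lemma~\ref{jets}(b) gives $w_{ab}=\theta_l$. Next take $\rho+1$ points that include $p_0$. Then $B_\kappa=\kappa_{p_0}(\theta_l-w_{p_0})F'(p_0)$. The functional $F'(p_0)$ is nonzero on $\Lambda_0^l$ by Lemma~\ref{indep}, so $w_{p_0}=\theta_l$. This proves the claim.

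Since $\epsilon$ is nonzero on $\Lambda_0^l$, the extension in Lemma~\ref{jets}(a) can be chosen in $\ker\epsilon$. From now on count the exceptional index, if there is one, as special. The terms of \eqref{interp} with two special indices are then absorbed in $\psi/\sigma$, and the proof of Lemma~\ref{horizontal} applies unchanged. After subtracting a vector, we may apply $(\dagger)$ to $\phi(f)$ for all $f\in I'$.

Let $s$ be special. By Lemma~\ref{jets}(c), at most one point of $\Delta_s$ is outside $\Theta'$. Suppose that $v_p,v_{p'}\not\equiv0$ at two points of $\Delta_s\cap\Theta'$. The same lemma gives $\lambda\in\ker\epsilon$ such that $f_\lambda$ is singular at the other points of $\Delta_s$, and $\phi(f_\lambda)$ is nonzero at $p$ or $p'$. But $\phi(f_\lambda)$ vanishes at $N-3$ points of $\Delta_s$, which contradicts $(\dagger)$. So every $\phi(f)$ vanishes at $N-2$ points of each special $\Delta_s$, and $\phi=0$.
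\end{proof}

Let $\bar S_k$ be the space of forms of degree $k$ in $x_1,x_2,x_3$. Suppose that a finite set $Y\subset\C^3$ has $I_{k-1}(Y)=0$ and imposes independent conditions on $S_k$. Let $\Psi(Y)\subset\bar S_k$ be the space of leading forms of $I_k(Y)$. Then $\Psi(Y)\cong I_k(Y)$, and $\bar S_k/\Psi(Y)\cong\C^Y/S_{k-1}$. Up to sign, the differential of $\Psi$ sends $v$ to the map
\begin{equation}\label{dPsi}
I_k(Y)\longrightarrow\C^Y/S_{k-1},\qquad f\longmapsto(\partial_{v_z}f(z))_z .
\end{equation}

\begin{lem}\label{birational}
A general set $Y$ of $n$ points is determined by $\Psi(Y)$ up to $\Dil$.
\end{lem}

\begin{proof}
For $Y$ near $\Gamma^\circ$ and any hyperplane $I'\subset I_k(Y)$, every motion of $(Y,I')$ has $\phi=\partial_e$. Otherwise take counterexamples with $Y\to\Gamma^\circ$, and normalize $\phi$ to have norm one and to be orthogonal to all the maps $\partial_e|_{I'}$. Along a subsequence $I'$ and $\phi$ converge, and then so do the classes of the $v_z$ at the points of $\Theta'$. The limit contradicts Lemma~\ref{hyperplane}. The property is constructible, so it holds for general $Y$.

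By Lemma~\ref{jets}(c) and symmetry, the differentials of $I_k(Y)$ at any two points of a general $Y$ can be prescribed independently. Hence, modulo trivial motions, the maps \eqref{dPsi} of rank one are exactly those obtained by moving a single point $z$. The image of such a map is the line $L_z$ spanned by the characteristic function of $z$. These lines are distinct. We also see that $\Psi$ is generically finite modulo $\Dil$.

Suppose that $\Psi(Y)=\Psi(Y')$, with $Y$ and $Y'$ both general. Modulo $\Dil$, the configuration $Y'$ is then locally an analytic function of $Y$, and tangent vectors of rank one correspond. So the points can be matched, $z\leftrightarrow z'$, in such a way that $L_z=L_{z'}$ and moving $z$ alone moves $z'$ alone.

The equalities $L_z=L_{z'}$ show that a diagonal matrix carries $S_{k-1}|_Y$ to $S_{k-1}|_{Y'}$. That is, a projective transformation $g$ carries $Y$ to $Y'$ in the Veronese embedding of degree $k-1$. When $z$ moves, the other points stay fixed and contain a projective frame, so $g$ stays fixed. Thus $g$ preserves the Veronese variety, and $g\in PGL_4$. The coset $\Dil\cdot g$ does not change when any one point moves, so it is constant.

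The preimage of $\sum_{z\in T}L_z$ in $\bar S_k$ is $\Psi(Y\setminus T)$, as long as $|Y\setminus T|\ge\dim S_{k-1}$. Therefore $\Psi(gY_1)=\Psi(Y_1)$ for general sets $Y_1$ of $\dim S_{k-1}+1$ points. Specialize $k+1$ of these points to a general line. Then $\Psi(Y_1)$ is the hyperplane of forms vanishing in the direction of that line. So $g$ takes a general line to a parallel one, and $g\in\Dil$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{serre}]
Choose a monomial basis of $\C^{\Gamma^\circ}$ consisting of all monomials of degree $<k$ and some of degree $k$. The corresponding affine chart of $P_{n,3}$ is invariant under $\Dil$. Write it as $\C^3\times\Spec R$, where $\Spec R$ is the locus with center of mass $0$. By \eqref{scaled}, the domain $R$ is nonnegatively graded, and $R_0$ is generated by the coordinates of $\Psi$. By Lemma~\ref{birational}, the projective morphism
$$\pi:\Proj R\longrightarrow\Spec R_0$$
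is birational.

Suppose that $R$ satisfies $(S_2)$. A regular function on $\Proj R$ is a quotient $a/b$ with $a,b\in R_0$ and $b\neq0$. On $\Spec R$ it is regular outside $V(R_+,b)$, which has codimension at least two. So it lies in $R$, and hence in $R_0$. Thus $\pi_*\mathcal O=\mathcal O$, and the fibers of $\pi$ are connected.

Since $\Gamma^\circ$ is $k$-rigid, it gives an isolated point of its fiber. A different choice of one of the removed points $z_i$ gives a set $\Gamma^\bullet\ne\Gamma^\circ$ with the same $I_k$, and hence a point of the same fiber. So some $g\in\Dil$ with $g\ne1$ carries $\Gamma^\circ$ to $\Gamma^\bullet$, and it preserves $I_k(\Gamma^\circ)$. An element $f$ of this space is determined by its leading form. Therefore $f\circ g=c^kf$, where $c$ is the ratio of $g$.

If $c\ne1$, take the fixed point of $g$ as the origin. Then no $f$ has a part of degree $k-1$, contrary to Lemma~\ref{weightone}. If $c=1$, every $f$ is constant in the direction of the translation, contrary to Lemma~\ref{jets}(c). So $R$ does not satisfy $(S_2)$.
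\end{proof}

\begin{thebibliography}{99}

\bibitem{CY}
K. C. Chung, T. H. Yao, On lattices admitting unique Lagrange interpolations, SIAM J. Numer. Anal. \textbf{14} (1977), 735--743.

\bibitem{EGH}
David Eisenbud, Mark Green, Joe Harris, Cayley--Bacharach theorems and conjectures, Bull. Amer. Math. Soc. \textbf{33} (1996), 295--324.

\bibitem{Ec}
Eren Ercan, Counterexamples to Haiman's conjectures in every dimension greater than two, arXiv:2611.41207.

\bibitem{Er}
Daniel Erman, Murphy's law for Hilbert function strata in the Hilbert scheme of points, arXiv:1205.0587.

\bibitem{EV}
Daniel Erman, Mauricio Velasco, A syzygetic approach to the smoothability of zero-dimensional schemes, Adv. Math. \textbf{224} (2010), 1143--1166.

\bibitem{Fo}
John Fogarty, Algebraic families on an algebraic surface, Amer. J. Math. \textbf{90} (1968), 511--521.

\bibitem{Ga}
Maciej Ga\l\k{a}zka, Nonnormality and depth of smoothable components of Hilbert schemes of points, preprint, 2026, as cited in \cite{Ec}.

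\bibitem{GM}
Maciej Ga\l\k{a}zka, Mateusz Micha\l ek, Non-Gorenstein singularities of the smoothable component of the Hilbert scheme, arXiv:2612.28277.

\bibitem{Ha}
Mark Haiman, Hilbert schemes, polygraphs and the Macdonald positivity conjecture, J. Amer. Math. Soc. \textbf{14} (2001), 941--1006.

\bibitem{Je}
Joachim Jelisiejew, Pathologies on the Hilbert scheme of points, Invent. Math. \textbf{220} (2020), 581--610.

\bibitem{Lee}
Kyungyong Lee, The singularities of the principal component of the Hilbert scheme of points, J. Algebra \textbf{324} (2010), 1347--1363.

\bibitem{LV}
Seok Hyeong Lee, Ravi Vakil, Mn\"ev--Sturmfels universality for schemes, in \emph{A celebration of algebraic geometry}, Clay Math. Proc. \textbf{18}, Amer. Math. Soc., 2013; arXiv:1202.3934.

\bibitem{MS}
Ezra Miller, Bernd Sturmfels, \emph{Combinatorial commutative algebra}, Graduate Texts in Mathematics \textbf{227}, Springer, 2005.

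\bibitem{Va}
Ravi Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}
\end{document}
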